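\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, latexsym}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\ve{\varepsilon}
\def\oT{{\mathbf T}}
\def\cP{{\mathcal P}}
\def\cE{{\mathcal E}}
\def\D{\Delta}
\def\supp{\operatorname{supp}}
\def\rk{\operatorname{rk}}
\def\sgn{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{note}[theorem]{Remark}

\begin{document}

\begin{center}
\textbf{ON WIENER NORM OF SUBSETS OF FINITE ABELIAN GROUPS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
Abstract.
\end{center}

{\it \small
We prove that a subset of an arbitrary finite abelian group has Wiener norm $\gg\log L$,
where $L$ is the number of cosets needed to write its characteristic function as a linear
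combination with rational coefficients from $[-1,1]$. The order $\log L$ is best possible.
For all cyclic groups, and for all groups of bounded rank, the same holds with coefficients
$\pm1$. For these groups this is the optimal bound in Cohen's idempotent theorem.}

\bigskip
\section{Introduction}
\bigskip

Let $G$ be a finite abelian group of order $N$, and let $\widehat G$ be the group of its
characters. The Fourier coefficients and the Wiener norm of a function $f:G\to\C$ are
$$\hat f(\gamma)=\frac1N\sum_{x\in G}f(x)\overline{\gamma(x)},\qquad
\|f\|_A=\sum_{\gamma\in\widehat G}|\hat f(\gamma)|.$$
Since $f=\sum_\gamma\hat f(\gamma)\gamma$, we have $\max|f|\le\|f\|_A$ and
$\|fg\|_A\le\|f\|_A\|g\|_A$. In particular,
\begin{equation}\label{trivial}
\|f\|_A\ge1
\end{equation}
for every nonzero $f:G\to\Z$. We write $\chi_A$ for the characteristic function of a set $A$,
and $\Z_N=\Z/N\Z$. All implied constants are absolute.

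Lower bounds for $\|\chi_A\|_A$ have been studied most in the groups $\Z_p$ of prime order.
There the expected estimate, attained up to a constant by arithmetic progressions, is
\begin{equation}\label{conj}
\|\chi_A\|_A\gg\log|A|\qquad(2\le|A|<p/2).
\end{equation}
Its analog in $\Z$ is Littlewood's conjecture, settled in \cite{Kon} and \cite{MPS}.
For $|A|\gg p$, Green and Konyagin \cite{GK} obtained the lower bound $(\log p)^{1/3-o(1)}$,
and Sanders \cite{S1} raised the exponent to $1/2$. Konyagin and Shkredov proved (\ref{conj})
for $|A|\le\exp((\log p/\log\log p)^{1/3})$ in \cite{KS1}, and treated larger sets in \cite{KS2}.

\begin{theorem}[\cite{KS2}]\label{medium}
If $A\subset\Z_p$ and $\exp((\log p/\log\log p)^{1/3})\le|A|\le p/3$, then
$$\|\chi_A\|_A\gg(\log(p/|A|))^{1/3}(\log\log(p/|A|))^{-1+o(1)}.$$
\end{theorem}
For subsequent work see Schoen \cite{Sch} and, for the groups $\Z_p^d$, Gabdullin \cite{Gab}.

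In a general group every coset of a subgroup has norm $1$, so $|A|$ has to be replaced by the
number of cosets from which $A$ is built. For $f:G\to\Z$ let $L(f)$ be the least $L$ such that
\begin{equation}\label{repr}
f=\sum_{j=1}^Lc_j\chi_{x_j+H_j},\qquad c_j\in\Q\cap[-1,1],
\end{equation}
where $H_j$ are subgroups of $G$. Let $L_\Z(f)$ be the least $L$ when we require $c_j=\pm1$.
Clearly, $\|f\|_A\le L(f)\le L_\Z(f)$. For $A\subset\Z_p$ with $|A|<p/2$ we have
\begin{equation}\label{Lprime}
L(\chi_A)=L_\Z(\chi_A)=|A|.
\end{equation}
An upper bound for $L_\Z(f)$ in terms of $\|f\|_A$ is a quantitative form of Cohen's idempotent
theorem \cite{Coh}. The first one is due to Green and Sanders, who suggested
\cite[Section 9]{GS} that the true bound may be $\exp(O(\|f\|_A))$. The strongest published
result for general $G$ that we know of is the following.

\begin{theorem}[Sanders \cite{S3}]\label{Sanders}
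If $f:G\to\Z$ and $\|f\|_A\le K$, then $L_\Z(f)\le\exp(K^{4+o(1)})$.
\end{theorem}
In $\Z_p$ this gives $\|\chi_A\|_A\gg(\log|A|)^{1/4-o(1)}$.

We obtain the logarithmic bound in every finite abelian group.

\begin{theorem}\label{main}
Let $G$ be a finite abelian group and let $f:G\to\Z$ be nonzero. Then
\begin{equation}\label{mainQ}
\|f\|_A\gg\log L(f).
\end{equation}
If $G$ is generated by $r\ge1$ elements, then also
\begin{equation}\label{mainZ}
\|f\|_A\gg\frac1r\log L_\Z(f).
\end{equation}
\end{theorem}

By (\ref{Lprime}), the case $G=\Z_p$ contains (\ref{conj}), and progressions show that the
logarithm cannot be replaced by a function of faster growth. The main concern of this note is
the groups with many subgroups. For example, summing (\ref{repr}) over $\Z_N$ we get a bound in
terms of the size alone for an arbitrary modulus.

\begin{corollary}
Let $A\subset\Z_N$ be nonempty, and let $\ell$ be the least number of terms in a representation
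$|A|=\pm N_1\pm\dots\pm N_\ell$ by divisors $N_j$ of $N$, repetitions allowed. Then
$\|\chi_A\|_A\gg\log\ell$.
\end{corollary}

Theorem~\ref{main} is derived from a structural result. As usual, $H^\perp$ is the group of
characters trivial on $H$.

\begin{theorem}\label{structure}
Every nonzero $f:G\to\Z$ is a sum of nonzero functions $f_j:G\to\Z$ with
$\sum_j\|f_j\|_A\le2\|f\|_A$ and with the following property. For each $j$ there is a subgroup
$H_j$ such that $\supp f_j$ meets at most $\exp(O(\|f_j\|_A))$ cosets of $H_j$, and
$\supp\hat f_j$ meets at most $\exp(O(\|f_j\|_A))$ cosets of $H_j^\perp$.
\end{theorem}

\bigskip

Thus the bound suggested by Green and Sanders holds as stated for groups of bounded rank, and
with rational coefficients for all finite abelian groups. We have not been able to remove the
factor $1/r$ from (\ref{mainZ}), so for coefficients $\pm1$ and unbounded rank their question
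is not answered here.

As in \cite{GS}, we argue by splitting $f$ into summands of smaller norm. Our summands are
exactly integer--valued, and they are found from ranks of random matrices (Sections 2 and 3).
The splitting can be done along any subgroup. In Sections 4 and 5 we find a suitable subgroup,
using the Galois invariance of $\supp\hat f$.

\bigskip
\section{Ranks of random submatrices}
\bigskip

In this section and the next one $H$ is a fixed subgroup of $G$. For $f:G\to\C$ and
$\xi\in\widehat H$ put
$$f_\xi(y)=\frac1{|H|}\sum_{x\in H}f(x+y)\overline{\xi(x)}
=\sum_{\gamma|_H=\xi}\hat f(\gamma)\gamma(y).$$
Then
\begin{equation}\label{graded}
f=\sum_\xi f_\xi,\qquad\|f\|_A=\sum_\xi\|f_\xi\|_A,\qquad
(fg)_\xi=\sum_{\xi'\xi''=\xi}f_{\xi'}g_{\xi''}.
\end{equation}
Let $S_H(f)=\{\xi:f_\xi\ne0\}$. So $|S_H(f)|$ is the number of cosets of $H^\perp$ meeting
$\supp\hat f$. For finite sequences $X,Y$ of elements of $G$ consider the matrix
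$$f[X,Y]=(f(x+y))_{x\in X,\,y\in Y}.$$
The column space of $f[H,G]$ is translation invariant, hence it is spanned by the characters
from $S_H(f)$. Therefore $\rk f[H,G]=|S_H(f)|$.

We start with a well--known form of the uncertainty principle.

\begin{lemma}\label{uncert}
Let $V$ be a translation invariant space of functions on $H$ over any field, $\dim V=s\ge1$.
If the restrictions of these functions to $Z\subset H$ form a space of dimension $j$, then
$|Z|\le j|H|/s$. In particular, $|\supp v|\ge|H|/s$ for every nonzero $v\in V$.
\end{lemma}

{\bf Proof.} Take a set $J$ of $s$ points whose evaluation functionals are independent on $V$.
Every translate of $J$ has the same property, so $|Z\cap(J+x)|\le j$. Now average over $x\in H$.
For the last assertion take the zero set of $v$, for which $j\le s-1$.
$\hfill\Box$

\begin{lemma}\label{det}
Let $f:G\to\Z$, let $Y$ be a sequence of at most $2m$ elements of $G$, and let $X$ consist of
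$m$ independent uniformly distributed elements of $H$. Then
$$\E\rk f[X,Y]\le\sum_{\xi\in\widehat H}\log_2\left(1+2m^2\|f_\xi\|_A^2\right).$$
\end{lemma}

{\bf Proof.} Put $T=f[X,Y]$, $T_0=f[H,Y]$. By the Cauchy--Binet formula, $\det(I+T^*T)$ is the
sum of the squares of all minors of $T$, including the empty one. These minors are integers,
and every subset of a row basis is the set of rows of a nonzero minor. Hence
$\det(I+T^*T)\ge2^{\rk T}$. The function $\log\det$ is concave on positive definite matrices,
and $\E\,T^*T=m|H|^{-1}T_0^*T_0$. So
$$\E\rk T\le\log_2\det\left(I+m|H|^{-1}T_0^*T_0\right)
=\log_2\det\left(I+m|H|^{-1}T_0T_0^*\right).$$
In the orthonormal basis $|H|^{-1/2}\xi$ the last matrix has the diagonal entries
$$1+m\sum_{y\in Y}|f_\xi(y)|^2\le1+2m^2\|f_\xi\|_A^2,$$
and Hadamard's inequality completes the proof.
$\hfill\Box$

\bigskip

The next lemma provides a value of $m$ for which this estimate is much smaller than $m$.

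\begin{lemma}\label{scale}
Let $w_1\ge w_2\ge\dots\ge0$, $\sum w_j\le K$, $0<\eta<1$, and $m_0\ge1$. There is an integer
$m\in[m_0,2^{1+4K/\eta}m_0]$ such that for all integers $l\ge0$
\begin{equation}\label{scale1}
\sum_{m<j\le2^{l+1}m}w_j\le\eta(l+1),\qquad w_{2^lm}\le\frac{\eta(l+1)}{2^lm},
\end{equation}
and
\begin{equation}\label{scale2}
\sum_{j>m}w_j^2\ll\frac{\eta^2}m,\qquad\sum_{j\ge1}\log_2(1+2m^2w_j^2)\ll\sqrt\eta\,m.
\end{equation}
\end{lemma}

{\bf Proof.} Put $b_\mu=2^\mu w_{2^\mu}$ for integers $\mu\ge0$. Then $\sum b_\mu\le2K$.
Call $\nu$ exceptional if $\sum_{\mu\in J}b_\mu>\eta|J|$ for some interval $J\ni\nu$ of
nonnegative integers. Any finite set of exceptional numbers can be covered by such intervals
with multiplicity at most two. So there are at most $4K/\eta$ exceptional numbers, and we can
take $m=2^\nu$ in the required range with $\nu$ not exceptional.

Since $\sum_{2^\mu<j\le2^{\mu+1}}w_j\le b_\mu$, we get (\ref{scale1}). The second inequality in
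(\ref{scale1}) gives the first one in (\ref{scale2}). Hence the terms with $j>m$ contribute
$O(\eta^2m)$ to the last sum. If $0\le l\le\nu$ and $2^{-l}m\le j<2^{1-l}m$, then
$mw_j\le2^lb_{\nu-l}\le2^l\eta(l+1)$. As $\log_2(1+2t^2)\ll\sqrt t$, the terms with $j\le m$
contribute
$$\ll\sum_{l\ge0}2^{-l}m\sqrt{2^l\eta(l+1)}\ll\sqrt\eta\,m.$$
The lemma is proved.
$\hfill\Box$

\bigskip
\section{Splitting of an integer--valued function along a subgroup}
\bigskip

The aim of this section is the following assertion.

\begin{lemma}\label{split}
Let $f:G\to\Z$ be nonzero, $K=\|f\|_A$, and $m_0\ge1$. Then $f=g+h$ with $g,h:G\to\Z$ such that
$|S_H(g)|\le e^{O(K)}m_0$, every coset of $H$ contains fewer than $|H|/m_0$ points of
$\supp h$, and
\begin{equation}\label{additive}
\|g\|_A+\|h\|_A\le\|f\|_A+\frac12.
\end{equation}
\end{lemma}

First we construct $g$ and $h$ without paying attention to their norms. The function $g$ is
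defined by a majority vote, in the spirit of the self--correction argument of \cite{BLR}.
Put $\ve=1/100$.

\begin{lemma}\label{vote}
Let $f:G\to\Z$, and suppose that $\E\rk f[X,Y]\le\ve m$ for all $Y$ as in Lemma~\ref{det}.
Then $f=g+h$ with $g,h:G\to\Z$, where $|S_H(g)|\le m$ and every coset of $H$ contains at most
$8\ve|H|/m$ points of $\supp h$.
\end{lemma}

{\bf Proof.} We define $g$ on each coset separately. The hypothesis is not affected by
translating $f$, so in the first four steps we assume that the coset is $H$.

\smallskip
{\it 1. Definition of $g$.} Let $X,Y,X',Y'$ be independent uniformly distributed elements of
$H^m$. Denote by $\cE(x;X,Z)$ the event that the row $f[x,Z]$ is a linear combination of the
rows of $f[X,Z]$. We claim that for each $x\in H$ the event $\cE(x;X,Y\cup Y')$ fails with
probability at most $\ve$. Indeed, shifting the rows by $t$ and the columns by $-t$ we see that
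this probability does not depend on $x$. So it equals $p_m$, where $p_j$ is the probability
that a random row is outside the span of $j$ other independent random rows. The sequence $p_j$
is nonincreasing, and
$$p_0+\dots+p_{m-1}=\E\rk f[X,Y\cup Y']\le\ve m,$$
which proves the claim. Consequently, for fixed $x,y\in H$ each of the events
$$\cE_1=\cE(x;X,Y\cup Y'),\qquad\cE_2=\cE(y;Y,X),$$
$$\cE_3=\cE(x;X',Y'),\qquad\cE_4=\cE(y;Y',X\cup X')$$
fails with probability at most $\ve$.

Let $T=f[X,Y]$, and let $T^+$ be its Moore--Penrose inverse. It is a rational matrix satisfying
$TT^+T=T$. Put
$$\Pi(x,y)=f[x,Y]\,T^+f[X,y]\qquad(x,y\in H),$$
and define $\Pi'$ in the same way from $X',Y'$. Clearly, $\rk\Pi\le\rk T$. If $f[x,Y]=aT$ and
$f[X,y]=Tb$ for a row $a$ and a column $b$, then
\begin{equation}\label{predict}
\Pi(x,y)=aTb=af[X,y]=f[x,Y]b.
\end{equation}
Suppose that $\cE_1,\dots,\cE_4$ hold, and let $a$ and $b'$ be the vectors of coefficients given
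by $\cE_1$ and $\cE_4$. Then
\begin{equation}\label{agree}
\Pi(x,y)=af[X,y]=af[X,Y']b'=f[x,Y']b'=\Pi'(x,y).
\end{equation}
Thus two independent copies of $\Pi(x,y)$ coincide with probability at least $1-4\ve$, and so
$\Pi(x,y)$ takes some value with probability at least $1-4\ve$. The distribution of $\Pi(x,y)$
depends only on $x+y$. We denote this value by $g(x+y)$, and obtain a function $g:H\to\Q$.

\smallskip
{\it 2. The rank of $g$.} Given $X,Y$, call the row $x$ good if $\cE_1$ fails with conditional
probability at most $1/4$. Call the column $y$ good if $\cE_2$ holds and $\cE_4$ fails with
conditional probability at most $1/4$. By Markov's inequality, a fixed row is bad with
probability at most $4\ve$, and a fixed column is bad with probability at most $5\ve$.
If $x$ and $y$ are good, then, since $1/4+1/4+\ve+4\ve<1$, there are $X',Y'$ for which all four
events hold and $\Pi'(x,y)=g(x+y)$. By (\ref{agree}),
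\begin{equation}\label{good}
\Pi(x,y)=g(x+y)\quad\mbox{for good $x$ and good $y$.}
\end{equation}
Let $s=\rk g[H,H]$ and fix a nonsingular $s\times s$ submatrix of $g[H,H]$. After deleting its
bad rows and columns we get a submatrix of $\Pi$, and each deletion lowers the rank by at most
one. Taking expectations we find $s-9\ve s\le\ve m$, whence $s\le2\ve m$.

\smallskip
{\it 3. The support of $f-g$.} Let $D=\{y\in H:f(y)\ne g(y)\}$, $|D|=\alpha|H|$, and take $x=0$.
With probability at least $1-4\ve-10\ve\ge1/2$ the pair $X,Y$ is such that the row $0$ and at
least half of the columns from $D$ are good. For such $X,Y$ the event $\cE_1$ fails whenever
$Y'$ contains a good $y\in D$. Indeed, otherwise (\ref{predict}) and (\ref{good}) would give
$f(y)=af[X,y]=\Pi(0,y)=g(y)$. Therefore $1-(1-\alpha/2)^m\le2\ve$, and so $\alpha\le8\ve/m$.

\smallskip
{\it 4. Integrality.} Suppose that the least common denominator $k$ of the values of $g$ has a
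prime divisor $q$. The function $kg$ is nonzero modulo $q$ and vanishes modulo $q$ outside $D$.
Its translates span a space of dimension at most $s$ over the field $\Z_q$. Lemma~\ref{uncert}
gives $\alpha s\ge1$, whereas $\alpha s\le16\ve^2$. So $g$ is integer--valued.

\smallskip
{\it 5. All cosets together.} Now $g$ and $h=f-g$ are defined on $G$. The column space of
$g[H,G]$ is the sum of the column spaces of the matrices $g[H,y+H]$. Each of them is translation
invariant and has dimension at most $2\ve m$. If $|S_H(g)|>m$, then some of them have a sum $V$
of dimension $s'\in(m/2,m]$. Choose a sequence $Y$ of $s'$ elements of $G$ such that the columns
of $g[H,Y]$ form a basis of $V$. By Lemma~\ref{uncert}, the span of at most $s'/2$ rows of
$g[H,Y]$ contains at most half of all its rows. Hence $\E\rk g[X,Y]\ge s'/4>m/8$. On the other
hand, $h[X,Y]$ has on average at most $8\ve m$ nonzero entries, so
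$$\E\rk g[X,Y]\le\E\rk f[X,Y]+\E\rk h[X,Y]\le9\ve m<m/8.$$
This contradiction shows that $|S_H(g)|\le m$.
$\hfill\Box$

\bigskip

{\bf Proof of Lemma~\ref{split}.} Enumerate $\widehat H$ so that the numbers
$w_j=\|f_{\xi_j}\|_A$ do not increase, and put $w_j=0$ for $j>|H|$. Take $m$ from
Lemma~\ref{scale}, where $\eta$ is a sufficiently small absolute constant. By Lemma~\ref{det}
and (\ref{scale2}), we can apply Lemma~\ref{vote}. It remains to check (\ref{additive}).

Let $\Sigma=S_H(g)\cup\{\xi_j:j\le m\}$, so $|\Sigma|\le2m$. Put
$\cP\psi=\sum_{\xi\in\Sigma}\psi_\xi$, and
$$u=\cP h,\qquad v=h-\cP h=f-\cP f.$$
Then $g=\cP f-u$, $h=u+v$, and $\|\cP f\|_A+\|v\|_A=K$. So it is enough to prove that
$\|u\|_A\le1/20$.

We first estimate $u$ in the weaker norm
$$\|\psi\|_*=\max_{y\in G}\sum_\xi|\psi_\xi(y)|\le\|\psi\|_A.$$
Fix $y$, and let $\sigma$ and $\sigma'$ be the sums of $|h_\xi(y)|^2$ over $\xi\in\Sigma$ and
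over $\xi\notin\Sigma$. The mean value of $h^2$ on $y+H$ is $\sigma+\sigma'$. The bound for
$\supp h$ and the Cauchy--Schwarz inequality give $|h_\xi(y)|^2\le8\ve(\sigma+\sigma')/m$.
Hence $\sigma\le16\ve(\sigma+\sigma')$, and so $\sigma\le\sigma'\le\sum_{j>m}w_j^2$.
By (\ref{scale2}) and the Cauchy--Schwarz inequality again,
\begin{equation}\label{weak}
\|u\|_*\ll\eta.
\end{equation}

To pass to the Wiener norm we use the identity $e(u)=e(-v)$, where $e(t)=\exp(2\pi it)$. It holds
because $h$ is integer--valued. Write $v=\sum_{l\ge0}v_l$, where $v_l$ is the sum of $f_{\xi_j}$
over $2^lm<j\le2^{l+1}m$, $\xi_j\notin\Sigma$. Expanding the exponentials in power series and
using (\ref{scale1}), we get
$$e(-v)-1=\sum_{l\ge0}(e(-v_l)-1)\,e(-v_0-\dots-v_{l-1})=\sum_{l\ge0}v_l\psi_l$$
with $\|\psi_l\|_A\le2\pi\exp(2\pi\eta(l+1))$. By (\ref{graded}), we have
$\|(v_l\psi_l)_\xi\|_A\le w_{2^lm}\|\psi_l\|_A$ for every $\xi$. Therefore
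\begin{equation}\label{tail}
\|\cP(e(-v)-1)\|_A\le2m\sum_{l\ge0}\frac{\eta(l+1)}{2^lm}\,2\pi\exp(2\pi\eta(l+1))\ll\eta.
\end{equation}
The function $u$ is a fixed point of the map
$$\Theta(\psi)=\frac1{2\pi i}\,\cP\bigl(e(-v)-e(\psi)+2\pi i\psi\bigr).$$
Both norms $\|\cdot\|_A$ and $\|\cdot\|_*$ are submultiplicative, and $\cP$ does not increase
them. So, for either norm, $\Theta$ has Lipschitz constant at most $\exp(\pi/10)-1<1/2$ on the
closed ball of radius $1/20$ about zero. For small $\eta$, (\ref{tail}) shows that $\Theta$ maps
each of the two balls into itself. Hence it has exactly one fixed point in each of them. The ball
for $\|\cdot\|_A$ is contained in the ball for $\|\cdot\|_*$, so these fixed points coincide.
By (\ref{weak}), they are equal to $u$. Thus $\|u\|_A\le1/20$.
$\hfill\Box$

\bigskip
\section{Kleinbock--Margulis theorem and progressions close to their dilates}
\bigskip

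For $B\subset G$ we write $\lambda\cdot B=\{\lambda b:b\in B\}$, while $kB$ stands for the sum
of $k$ copies of $B$. A proper symmetric coset progression of dimension $d$ is a set
\begin{equation}\label{progr}
P=H_0+\{z_1x_1+\dots+z_dx_d:\,z_j\in\Z,\ |z_j|\le L_j\},
\end{equation}
where $H_0$ is a subgroup, $L_j$ are positive integers, and $|P|=|H_0|\prod_j(2L_j+1)$.
We show that $P$ is close to a subgroup if it is close to many of its dilates. It will be
essential that the power of $V$ below does not depend on $d$.

\begin{lemma}\label{dilates}
Let $P$ be as in (\ref{progr}) and $0<\theta\le1$. Suppose that $|P+\lambda\cdot P|\le V|P|$ for
at least $\theta N$ residues $\lambda\in\Z_N$. Then there is a subgroup $H$ such that
$$|H|\le MV|P|,\qquad|H\cap P|\ge\frac{|P|}{MV},\qquad\mbox{where }M=(2/\theta)^{O(d^3)}.$$
\end{lemma}

Let $\D$ be a lattice of full rank in a Euclidean space of dimension $k\ge1$. We call a subspace
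rational if it is spanned by vectors of $\D$. By $\det$ we denote the covolume of a lattice in
its linear span, with $\det\{0\}=1$. Blichfeldt's principle, applied to a ball of radius $1/2$,
gives
\begin{equation}\label{Blich}
|\{x\in\D:|x|\le1\}|\ge k^{-k}/\det\D.
\end{equation}
In the other direction, suppose that the dual lattice $\D^*$ has no nonzero vectors shorter than
$\delta$. By the transference theorem \cite{Ban}, $\D$ contains $k$ independent vectors of length
at most $k/\delta$, so its covering radius is at most $k^2/\delta$. Comparing volumes, we get for
every $z$ and $a>0$
\begin{equation}\label{transfer}
|\{x\in\D:|x-z|\le a\}|\le(2a+2k^2/\delta)^k/\det\D.
\end{equation}

Our main tool is a particular case of the nondivergence theorem of Kleinbock and Margulis.

\begin{lemma}\label{KM}
Let $J$ be a linear map with $J^2=0$, and $u_t=I+tJ$. Suppose that
$\sup_{0<t<T}\det u_t(\D\cap F)\ge1$ for every rational subspace $F$. Then for any $\delta>0$
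the set of $t\in(0,T)$ such that $u_t\D$ has a nonzero vector shorter than $\delta$ has measure
at most $C^k\delta^{1/k}T$, where $C\ge2$ is an absolute constant.
\end{lemma}
See \cite{KM}, Theorem 5.2. The Pl\"ucker coordinates of $u_t(\D\cap F)$ are polynomials in $t$
of degree at most $k$, so they are $(4k,1/k)$--good by Proposition 3.2 of \cite{KM}. The maximum
norm is used there, which is accounted for by taking $\rho=2^{-k}$. For $\delta>2^{-k}$ the
assertion is trivial.

The hypothesis of Lemma~\ref{KM} holds for all large $T$ provided that
\begin{equation}\label{stable}
\det(\D\cap F)\ge1\quad\mbox{for all $J$--invariant rational $F$.}
\end{equation}
Indeed, only finitely many rational $F$ have $\det(\D\cap F)<1$. None of them is invariant,
so for each of them some Pl\"ucker coordinate of $u_t(\D\cap F)$ is a nonconstant polynomial.

\bigskip

{\bf Proof of Lemma~\ref{dilates}.} We may assume that $d\ge1$. Let
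$\Gamma=\prod_jL_j^{-1}\Z\subset\R^d$, let $\pi:\Gamma\to G/H_0$ send $(z_j/L_j)_j$ to
$\sum z_jx_j+H_0$, and let $\Gamma_0=\ker\pi$. The set $R=\Gamma\cap[-1,1]^d$ is mapped
bijectively onto $P/H_0$. In $\R^d\times\R^d$ consider
$$\D=\Gamma_0\times\Gamma,\qquad J(x,y)=(y,0),\qquad u_t=I+tJ.$$
For an integer $\lambda$ we have $u_\lambda\D=\{(x,y)\in\Gamma^2:\pi(x)=\lambda\pi(y)\}$.
If $|P+\lambda\cdot P|\le V|P|$, then $\pi(x)-\lambda\pi(y)$ takes at most $V|R|$ values on
$R\times R$, so one value is taken at least $|R|/V$ times. Passing to differences, we find
at least $|R|/V$ points of $u_\lambda\D$ in $[-2,2]^{2d}$. Consequently,
\begin{equation}\label{many}
|u_t\D\cap[-4,4]^{2d}|\ge|R|/V
\end{equation}
for $\lambda\le t<\lambda+1$. So (\ref{many}) holds on a periodic set of $t$ of density at least
$\theta$.

Choose a $J$--invariant rational subspace $F$, possibly zero, for which $D=\det(\D\cap F)$ is
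minimal. Consider two lattices: the image of $\D$ in $\R^{2d}/F$, with the map induced by $J$,
and the dual of $\D\cap F$ in $F$, with the map $-(J|_F)^*$. Their invariant rational subspaces
are $F'/F$ with $F'\supset F$ and $F\cap F'^\perp$ with $F'\subset F$, respectively, where $F'$
is rational and $J$--invariant. In both cases the covolume is $\det(\D\cap F')/D\ge1$.
So both lattices satisfy (\ref{stable}).

Apply Lemma~\ref{KM} to them (a zero lattice is ignored) with
$\delta=(\theta C^{-2d}/4)^{2d}$ and large $T$. The exceptional sets have total measure at most
$\theta T/2$. Hence there is $t$ satisfying (\ref{many}) such that neither the image of $u_t\D$
in $\R^{2d}/F$ nor the dual of $u_t(\D\cap F)$ has a nonzero vector shorter than $\delta$.
By the first property, the points counted in (\ref{many}) lie in at most $(2d/\delta)^{O(d)}$
cosets of $F$. We have $\det u_t(\D\cap F)=D$, so by the second property and (\ref{transfer})
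each coset contains at most $(2d/\delta)^{O(d)}/D$ of them. Thus
$$D\le M_0V/|R|,\qquad M_0=(2/\theta)^{O(d^3)}.$$

Let $E_1=\{x:(x,0)\in F\}$, and let $E_2$ be the projection of $F$ to the second factor. The
invariance of $F$ means that $E_2\subset E_1$. The projection maps $\D\cap F$ onto a sublattice
of $\Gamma\cap E_2$ spanning $E_2$. Its kernel is $(\Gamma_0\cap E_1)\times\{0\}$, which therefore
has rank $\dim E_1$. Since projections do not increase volumes,
\begin{equation}\label{product}
\det(\Gamma_0\cap E_1)\det(\Gamma\cap E_2)\le D\le M_0V/|R|.
\end{equation}
Also, (\ref{Blich}) and $\Gamma_0\cap R=\{0\}$ imply
$$\det(\Gamma_0\cap E_1)\ge d^{-d},\qquad
\det(\Gamma\cap E_j)\ge\frac{d^{-d}}{|R\cap E_j|}\ge\frac{d^{-d}}{|R|}\quad(j=1,2).$$
Put $M=d^{2d}M_0$. Substituting these bounds in (\ref{product}), we get
$|R\cap E_2|\ge|R|/(MV)$ and $\det(\Gamma_0\cap E_1)\le d^dM_0V$. Hence
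$$|\pi(\Gamma\cap E_1)|=\frac{\det(\Gamma_0\cap E_1)}{\det(\Gamma\cap E_1)}\le MV|R|.$$
As $R\cap E_2\subset\Gamma\cap E_1$, the preimage of $\pi(\Gamma\cap E_1)$ in $G$ is the required
subgroup.
$\hfill\Box$

\bigskip
\section{Galois conjugation, sets with small doubling, and a dense coset}
\bigskip

Let $\oT_2(Q)$ be the number of solutions of $x_1+x_2=x_3+x_4$ in a set $Q$. We use three standard
facts about nonempty finite sets, see \cite{TV}. The first is Ruzsa's triangle inequality
\begin{equation}\label{Ruzsa}
|Z||X-Y|\le|X-Z||Z-Y|.
\end{equation}
The second is the Pl\"unnecke--Ruzsa inequality: if $|X+Y|\le M|X|$, then
$|kY-lY|\le M^{k+l}|X|$. The third is the Balog--Szemer\'edi--Gowers theorem.

\begin{lemma}\label{BSG}
If $\oT_2(Q)\ge|Q|^3/M$, $M\ge2$, then there is $B\subset Q$ with $|B|\ge M^{-O(1)}|Q|$ and
$|B\pm B|\le M^{O(1)}|B|$.
\end{lemma}

We also need Sanders' form of the Bogolyubov--Ruzsa lemma \cite[Theorem 1.1]{S2}.

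\begin{lemma}\label{BR}
If $B\subset G$ is nonempty and $|B+B|\le M|B|$, $M\ge2$, then $2B-2B$ contains a proper symmetric
coset progression of dimension $O(\log^6M)$ and size at least $\exp(-O(\log^7M))|B|$.
\end{lemma}

In \cite{KS2} results of this kind are applied to the set itself. We apply them to its
intersections with its dilates, and this yields a subgroup in place of a progression.

\begin{lemma}\label{coset}
Let $f:G\to\Z$ be nonzero, $\|f\|_A\le K$, $K\ge2$, $A=\supp f$, and $S=\supp\hat f$. Suppose that
$|A||S|\le UN$, where $U\ge e^K$. Then there are a subgroup $H$ and $x\in G$ such that
$$|H|\le U^{O(1)}|A|,\qquad|A\cap(x+H)|\ge U^{-O(1)}|A|.$$
\end{lemma}

{\bf Proof.} Put $n=|A|$, $s=|S|$, and write $a\lesssim b$ for $a\le U^{O(1)}b$. Note that
$\exp(O(\log^kK))\lesssim1$ for any fixed $k$. Let $\Z_N^*$ be the group of invertible residues.

\smallskip
{\it 1. Most nonzero Fourier coefficients are large.} The symmetric matrix $f[G,G]$ has rank $s$,
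and its nonzero singular values are $N|\hat f(\gamma)|$, $\gamma\in S$. The product of their
squares is the sum of the squares of all $s\times s$ minors. By Lemma~\ref{uncert}, the span of
$j$ independent rows contains at most $jN/s$ rows. So the number of row bases is at least
$$\frac1{s!}\prod_{j=0}^{s-1}N(1-j/s)=(N/s)^s.$$
Any row basis and any column basis determine a nonzero integer minor. It follows that
$$\prod_{\gamma\in S}s|\hat f(\gamma)|\ge1.$$
Each factor is at most $sKn/N\le U^2$. Hence $|\hat f(\gamma)|\ge U^{-6}/s$ for at least $3s/4$
characters $\gamma\in S$.

\smallskip
{\it 2. Intersections with dilates.} Let $\lambda\in\Z_N^*$. The numbers $\hat f(\gamma)$ and
$\hat f(\gamma^\lambda)$ are Galois conjugate, so $\gamma\mapsto\gamma^\lambda$ permutes $S$.
Thus for at least $s/2$ characters both numbers have modulus at least $U^{-6}/s$. For
$c(t)=\sum_xf(x)f(\lambda x+t)$, Parseval's identity gives
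$$\sum_{t\in G}c(t)^2=N^3\sum_\gamma|\hat f(\gamma)|^2|\hat f(\gamma^\lambda)|^2
\gtrsim(N/s)^3\gtrsim n^3.$$
Since $\sum_t|c(t)|\le K^2n^2$, there is $t_\lambda$ with $|c(t_\lambda)|\gtrsim n$. The function
$\psi(x)=f(x)f(\lambda x+t_\lambda)$ is integer--valued, $\|\psi\|_A\le K^2$, and its support
$Q$ satisfies $|Q|\gtrsim n$. By H\"older's inequality,
$$\left(\frac{|Q|}N\right)^3\le\Bigl(\sum_\gamma|\hat\psi(\gamma)|^2\Bigr)^3
\le\|\psi\|_A^2\sum_\gamma|\hat\psi(\gamma)|^4\le K^{12}\,\frac{\oT_2(Q)}{N^3}.$$
Lemma~\ref{BSG} now gives a set $B_\lambda$ such that
\begin{equation}\label{Blambda}
|B_\lambda|\gtrsim n,\qquad|B_\lambda\pm B_\lambda|\le K^{O(1)}|B_\lambda|,
\end{equation}
and both $B_\lambda$ and $B'_\lambda=\lambda\cdot B_\lambda+t_\lambda$ are contained in $A$.

\smallskip
{\it 3. One set serves many $\lambda$.} For nonempty $B,B'\subset A$ put
$$\omega_B(\gamma)=\frac1{|B|}\Bigl|\sum_{x\in B}\gamma(x)\sgn f(x)\Bigr|,\qquad
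\langle B,B'\rangle=\sum_\gamma|\hat f(\gamma)|\,\omega_B(\gamma)\omega_{B'}(\gamma).$$
Then $\langle B,B'\rangle\le K$, and
$\sum_\gamma|\hat f(\gamma)|\omega_B(\gamma)\ge|B|^{-1}\sum_{x\in B}|f(x)|\ge1$.
Averaging over $\lambda,\mu\in\Z_N^*$ and using the Cauchy--Schwarz inequality, we get
$$\E_{\lambda,\mu}\langle B_\lambda,B_\mu\rangle\langle B'_\lambda,B'_\mu\rangle
=\sum_{\gamma,\gamma'}|\hat f(\gamma)\hat f(\gamma')|
\Bigl(\E_\lambda\,\omega_{B_\lambda}(\gamma)\omega_{B'_\lambda}(\gamma')\Bigr)^2\ge K^{-2}.$$
So there are $\mu$ and $\Lambda_0\subset\Z_N^*$, $|\Lambda_0|\ge\varphi(N)/(2K^4)$, such that
$\langle B_\lambda,B_\mu\rangle$ and $\langle B'_\lambda,B'_\mu\rangle$ are both at least
$1/(2K^3)$ for $\lambda\in\Lambda_0$.

Let $(B,B')$ be either of these two pairs. By the Cauchy--Schwarz inequality and Parseval's
identity,
$$\langle B,B'\rangle^2\le\frac{K^2n}{|B|^2|B'|^2}\sum_z|B\cap(B'+z)|^2
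\le\frac{K^2n}{|B||B'|}\max_z|B\cap(B'+z)|.$$
Hence some $Z=B\cap(B'+z)$ has $|Z|\gtrsim n$. From (\ref{Ruzsa}) and (\ref{Blambda}) we get
$|B-B'|\le|B-B||B'-B'|/|Z|\lesssim n$. Thus
$$|B_\lambda-B_\mu|\lesssim n,\qquad|\lambda\cdot B_\lambda-\mu\cdot B_\mu|\lesssim n
\qquad(\lambda\in\Lambda_0).$$
Applying (\ref{Ruzsa}) with $Z=\lambda\cdot B_\lambda$, we obtain
$|\mu\cdot B_\mu-\lambda\cdot B_\mu|\lesssim n$. From now on let $B=B_\mu$ and
$\Lambda=\mu^{-1}\cdot\Lambda_0$. We have proved that
\begin{equation}\label{oneset}
|B-\lambda\cdot B|\lesssim n\qquad(\lambda\in\Lambda).
\end{equation}

\smallskip
{\it 4. The subgroup.} By Lemma~\ref{BR}, there is a proper symmetric coset progression
$P\subset2B-2B$ of dimension $d\ll\log^6K$ with $n\lesssim|P|\lesssim n$. For
$\lambda,\lambda'\in\Lambda$ put $Y=B\cup\lambda\cdot B\cup\lambda'\cdot B$. Then
$|Y-B|\lesssim|B|$ by (\ref{Blambda}) and (\ref{oneset}). The Pl\"unnecke--Ruzsa inequality gives
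$$|P+(\lambda+\lambda')\cdot P|\le|6Y-6Y|\lesssim|P|.$$
The sum over $\Z_N^*$ of an additive character of order $k$ is a Ramanujan sum. Its modulus is
$\varphi(N)/\varphi(k)$ for squarefree $k$, and zero otherwise. Therefore, with $q$ running over
primes,
$$\oT_2(\Z_N^*)=\frac{\varphi(N)^4}N\prod_{q\mid N}\left(1+\frac1{(q-1)^3}\right)
\ll\frac{\varphi(N)^4}N,$$
and $|\Lambda+\Lambda|\ge|\Lambda|^4/\oT_2(\Z_N^*)\gg K^{-16}N$.

So Lemma~\ref{dilates} applies with $V\lesssim1$ and $M=\exp(O(\log^{19}K))\lesssim1$. We get a
subgroup $H$ with $|H|\lesssim n$ and $|H\cap P|\gtrsim n$. Finally,
$|B+(H\cap P)|\le|3B-2B|\lesssim n$, so some $x$ has $\gtrsim n$ representations as a sum of an
element of $B$ and an element of $H\cap P$. For this $x$ we have $|A\cap(x+H)|\gtrsim n$.
$\hfill\Box$

\bigskip
\section{Proof of Theorems~\ref{structure} and \ref{main}}
\bigskip

{\bf Proof of Theorem~\ref{structure}.} Call a nonzero $f:G\to\Z$ indecomposable if it is not a
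sum of two nonzero integer--valued functions satisfying (\ref{additive}). If $f=g+h$ is such a
sum, then by (\ref{trivial}) both summands have norm at most $\|f\|_A-1/2$, and
$$(2\|g\|_A-1)+(2\|h\|_A-1)\le2\|f\|_A-1.$$
By induction, every nonzero $f:G\to\Z$ is a sum of indecomposable functions $f_j$ with
$$\sum_j\|f_j\|_A\le\sum_j(2\|f_j\|_A-1)\le2\|f\|_A-1.$$

It remains to find the subgroup for an indecomposable $f$. Let $K=\|f\|_A$ and $A=\supp f$.
Suppose that some coset of a subgroup $H$ contains $\beta|H|$ points of $A$, where $\beta>0$.
Apply Lemma~\ref{split} with $m_0=1/\beta$. Then $h\ne f$, that is, $g\ne0$. As $f$ is
indecomposable, $h=0$, and therefore
\begin{equation}\label{fewcosets}
|S_H(f)|\le e^{O(K)}/\beta.
\end{equation}
For $H=G$ this says that $|A||\supp\hat f|\le e^{O(K)}N$. So we can use Lemma~\ref{coset}, with
$2K$ in place of $K$ and $U=e^{O(K)}$. It gives a subgroup $H$ with $|H|\ge e^{-O(K)}|A|$ for
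which we can take $\beta\ge e^{-O(K)}$. Using (\ref{fewcosets}) for this subgroup, we get
$|S_H(f)|\le e^{O(K)}$. By Lemma~\ref{uncert}, every coset of $H$ meeting $A$ contains at least
$$|H|/|S_H(f)|\ge e^{-O(K)}|A|$$
points of $A$. Hence there are at most $e^{O(K)}$ such cosets.
$\hfill\Box$

\bigskip

{\bf Proof of Theorem~\ref{main}.} Let $K=\|f\|_A$. Restrict each $f_j$ from
Theorem~\ref{structure} to each coset of $H_j$ meeting its support. This writes $f$ as a sum of
$e^{O(K)}$ functions. Each of them is a translate of a function $g:H\to\Z$, extended by zero
outside a subgroup $H$, where $|g|\le2K$ and $g$ has at most $s=e^{O(K)}$ nonzero Fourier
coefficients on $H$. It suffices to prove that $L(g)\le e^{O(K)}$ and $L_\Z(g)\le e^{O(rK)}$.

If $\xi\in\widehat H$ has order $k$ and $\hat g(\xi)\ne0$, then $\hat g$ does not vanish at any of
the $\varphi(k)$ conjugates of $\xi$. Hence $\sqrt{k/2}\le\varphi(k)\le s$, and
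\begin{equation}\label{order}
k\le k_0:=2s^2.
\end{equation}
The sum of the terms $\hat g(\xi)\xi$ over one class of conjugate characters is rational--valued
and is bounded by $2Ks$. It is constant on each of the $k$ cosets of their common kernel. There
are at most $s$ classes, so $L(g)\le sk_0\lceil2Ks\rceil\le e^{O(K)}$. This proves (\ref{mainQ}).

For (\ref{mainZ}) we need a decomposition into periodic functions with integer values
(cf.\ \cite{KKKR}). Write $H$ as the product of its Sylow subgroups $H_q$. For each prime $q$
dividing $|H|$ and each $a\ge0$ choose representatives of the cosets of $q^a\cdot H_q$ in $H_q$.
Let $R_{q,a}$ be the operator on functions which replaces the $q$--coordinate of the argument by
the representative of its coset, and let $R_{q,-1}=0$. For a divisor $k=\prod q^{a_q}$ of $|H|$
put
$$g_k=\prod_q(R_{q,a_q}-R_{q,a_q-1})\,g,$$
the product being over all primes dividing $|H|$. Operators for different primes commute, and
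$R_{q,a}$ is the identity when $q^a=|H_q|$. So $g=\sum_kg_k$. The function $g_k$ is
integer--valued and constant on the cosets of $k\cdot H$. Each prime dividing $k$ at most doubles
the uniform norm, so $|g_k|\le2Kk$.

If $q^b$ is the exact power of $q$ dividing the order of $\xi$, then $R_{q,a}\xi=\xi$ for all
$a\ge b$. Hence the operator defining $g_k$ annihilates $\xi$ unless $k$ divides the order of
$\xi$. By (\ref{order}), $g_k=0$ for $k>k_0$. Finally, $H$ is generated by $r$ elements, because
$G$ is, and so $k\cdot H$ has index at most $k^r$ in $H$. Therefore
$$L_\Z(g)\le\sum_{k\le k_0}2Kk^{r+1}\le e^{O(rK)},$$
and (\ref{mainZ}) follows.
$\hfill\Box$

\begin{note}
The rank of $G$ enters only in the last estimate. So one may take for $r\ge1$ any bound for the
ranks of the Sylow $q$--subgroups with $q\le\exp(C\|f\|_A)$, where $C$ is an absolute constant.
The proof also shows that, to remove $r$ altogether, it is enough to consider functions of norm
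at most $K$ having only $e^{O(K)}$ nonzero Fourier coefficients.
\end{note}

\end{document}
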